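\documentclass{amsart}
\usepackage{amssymb,amsmath,enumerate}
\newtheorem{theo}{Theorem}
\newtheorem{lema}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{definition}[theo]{Definition}
\newcommand{\CC}{{\mathbb{C}}}
\newcommand{\QQ}{{\mathbb{Q}}}
\newcommand{\calO}{{\mathcal{O}}}
\newcommand{\calE}{{\mathcal{E}}}
\newcommand{\calN}{{\mathcal{N}}}
\newcommand{\calY}{{\mathcal{Y}}}
\newcommand{\calZ}{{\mathcal{Z}}}
\newcommand{\mm}{{\mathbf{m}}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ddb}{\partial_t\partial_{\bar t}}

\begin{document}
\title[Topological equisingularity in low dimensions]{Topological equisingularity of function germs with $1$-dimensional critical set in at most four variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fern\'andez de Bobadilla proved that a family of holomorphic germs in $n\geq 5$ variables with $1$-dimensional critical set is topologically $R$-equisingular whenever it is equisingular at the critical set. For holomorphic one-parameter families we prove the same for $n\leq 3$, and for $n=4$ unless the special member is log canonical and its projectivised tangent cone is a non-normal cubic or quartic. In this range, constant L\^e numbers therefore imply topological triviality. In place of the $h$-cobordism theorem we use a control function on the log canonical model.
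\end{abstract}

\maketitle

\section{Introduction}

This paper is about the restriction on the number of variables in the topological equisingularity theorem for germs with $1$-dimensional critical set.

Let $f_t:(\CC^n,O)\to(\CC,0)$ depend holomorphically on $t\in(\CC,0)$. The family is {\em topologically $R$-equisingular} if there is a germ of homeomorphism $(z,t)\mapsto(\varphi_t(z),t)$ with $\varphi_t(O)=O$ and $f_t\circ\varphi_t=f_0$. For isolated singularities and $n\neq 3$ this follows from the constancy of the Milnor number, by L\^e--Ramanujam~\cite{LR}, Timourian~\cite{Ti} and King~\cite{Ki}. The case $n=3$ is settled in the recent preprint~\cite{OA}.

For $1$-dimensional critical sets, Fern\'andez de Bobadilla~\cite{Bo} introduced {\em equisingularity at the critical set}: the critical curves form a topologically trivial family, and the transversal Milnor numbers do not jump away from the origin. His Theorem~A says that for $n\geq 5$ this implies topological $R$-equisingularity. The case $n\leq 4$ is recorded as open in~\cite{ET}, even under the stronger hypothesis of constant L\^e numbers. That paper treats a class of Newton non-degenerate line singularities.

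The difficulty for $n=4$ is not only that the transversal singularities are surfaces. The smooth part of $f_t^{-1}(0)$ may have a large local fundamental group; for the cone over a Kummer quartic it is infinite. A trivialisation must preserve this group, whereas the argument of L\^e and Ramanujam only controls homology. Our result is the following.\\

\noindent\textbf{Theorem A}. {\em Let $2\leq n\leq 4$, and let $f_t:(\CC^n,O)\to(\CC,0)$ be a holomorphic one-parameter family which is equisingular at the critical set. If $n=4$, assume that at least one of the following holds:
\begin{enumerate}[(a)]
\item the multiplicity of $f_0$ is different from $3$ and $4$;
\item the pair $(\CC^4,f_0^{-1}(0))$ is not log canonical at $O$;
\item the projectivised tangent cone of $f_0$ has at most isolated singularities.
\end{enumerate}
Then the family is topologically $R$-equisingular. The trivialisation is smooth outside the critical set, and on the critical set minus the origin.}\\

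By Theorem~B of~\cite{Bo}, whose proof does not use the assumption $n\geq5$, constant L\^e numbers imply equisingularity at the critical set. This gives\\

\noindent\textbf{Corollary B}. {\em Consider a holomorphic one-parameter family of germs with $1$-dimensional critical set whose L\^e numbers, either the generic ones or those for a fixed coordinate system, are defined and constant. If $n\leq 3$, or if $n=4$ and one of (a), (b), (c) holds, the family is topologically $R$-equisingular.}\\

We do not obtain the unconditional statement for $n=4$. After~\cite{Bo} and Theorem~A, the one case left open for holomorphic families is that of a log canonical threefold whose projectivised tangent cone is a non-normal cubic or quartic. Also, \cite{Bo} allows smooth dependence on the parameter and compares links and Milnor fibrations; we need holomorphic dependence and only treat $R$-equisingularity.

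The proof constructs a function $\rho$ which replaces the distance to the origin and has no critical points on the smooth part of $f_t^{-1}(0)$, in a neighbourhood independent of $t$. A homological argument shows that it suffices to find a modification which is equisingular outside a countable subset of the fibre over the origin. We prove that the log canonical model is such a modification. The main point is the behaviour along the double curves of its exceptional divisor. A degeneration there would make certain integrals larger for $t=0$ than for $t\neq0$, and this contradicts a maximum principle.

The use of logarithmic models, with a separate treatment of the log canonical case, comes from the work on isolated surface singularities in~\cite{Ok} and~\cite{OA}. We do not use their results. Our maximum principle rests on the construction of Viehweg and Zuo~\cite{VZ}, and on the idea of playing the iterated Kodaira--Spencer classes against each other, as in To and Yeung~\cite{TY}. The prototype of Proposition~\ref{simult} is Varchenko's theorem on the singularity index~\cite{Va}. Approximation by isolated singularities is the method of Iomdine, L\^e and Massey~\cite{Ma}.

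Section~2 collects consequences of the hypothesis, and Section~3 proves the maximum principle. Section~4 studies the log canonical model. Section~5 constructs $\rho$ under two conditions, which are checked in Section~6. Theorem~A is proved in Section~7.

\section{Equisingularity at the critical set}

\noindent\textbf{Setting and notation}. Let $M$ be a Stein neighbourhood of the origin of $\CC^n\times\CC$, $n\geq2$, with coordinates $(z,t)$. It is shrunk whenever necessary. Put
\[F(z,t):=f_t(z),\qquad T:=V(z),\qquad X:=V(F),\qquad \Sigma:=V(d_zF).\]
A subscript $t$ denotes a fibre of $t$. The measure associated with a holomorphic form $\alpha$ of top degree is written $|\alpha|^2$.

We recall the definition of~\cite{Bo}, allowing isolated singularities as well.

\begin{definition}
The family is {\em equisingular at the critical set} if either $\Sigma=T$ (that is, it is $\mu$-constant), or $\Sigma_0$ is a curve and, in a small ball $B$ and for small $t$:
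\begin{enumerate}
\item $\Sigma\setminus T$ is a smooth surface on which $t$ is a submersion;
\item $(\Sigma_t\cap B,O)$ is homeomorphic to $(\Sigma_0\cap B,O)$;
\item the generic transversal Milnor number is locally constant on $\Sigma\setminus T$.
\end{enumerate}
\end{definition}

This is assumed from now on. Since $\Sigma_t\cap B$ is connected, $\Sigma\subset X$.

\begin{lema}\label{basic}
\begin{enumerate}[(i)]
\item There is a holomorphic function $h\not\equiv0$ with $\Sigma\cap V(h)=T$. If a function $g$ vanishes on a $2$-dimensional component $\Sigma^i$ of $\Sigma$ exactly along $T$, then $(t,g)$ are local coordinates on $\Sigma^i\setminus T$ near the origin.
\item If $(t,g)$ are local coordinates of $\Sigma$ at $p\in\Sigma\setminus T$, then $(t,g,F)$ is a submersion on $M\setminus\Sigma$ near $p$. Hence the restrictions of $F$ to the fibres of $(t,g)$ form a $\mu$-constant family.
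\item There is $N_0$ such that, for each $N\geq N_0$, the families $F-\lambda h^N$ with $1\leq|\lambda|\leq2$ have critical set $T$ in a neighbourhood of the origin.
\item If $B$ is a small closed ball, then $X_t\cap B$ is contractible for small $t$.
\end{enumerate}
\end{lema}

\begin{proof}
(i) If $\Sigma=T$ take $h=z_1$. Otherwise let $S$ be the normalisation of $\Sigma^i$. The fibre $S_0$ is reduced, since it is generically reduced and $S$ is Cohen--Macaulay. The nearby fibres are smooth and connected. By (2) they are discs, meeting the preimage of $T$ once. By~\cite{BuG} the curve $S_0$ has Milnor number zero and is smooth. So $S$ has coordinates $(s,t)$ in which the preimage of $T$ is $V(s)$. A function with this zero set is a unit times a power of $s$, which proves the second assertion. The normalisation of $\Sigma$ is an isomorphism outside $T$, so some power of $s$ lies in the conductor. It gives $h$.

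(ii) Generic linear slices near $p$ form a $\mu$-constant family. By~\cite{LS} and~\cite[II.3.10]{Te}, every limit at $p$ of the hyperplanes $\ker dF$ contains $T_p\Sigma$. The kernel of a non-zero combination of $dt$ and $dg$ does not.

(iii) Let $\Gamma$ be the closure of $V(d_zF\wedge d_zh)\setminus\Sigma$. By (ii) we have $\Gamma\cap\Sigma\subset T$. The \L ojasiewicz inequality gives $|d_zF|\geq c|z|^k$ on $\Gamma$, while $|d_zh^N|=O(|z|^{N-1})$. So for $N>k+1$ there are no critical points outside $\Sigma$. There are none on $\Sigma\setminus T$, where $d_zh^N\neq0$.

(iv) By the proof of (ii), the fibres of $f_t$ over $0<|\eta|\leq\delta$ are transverse to $\partial B$ for small $t$ and $\delta$. Hence the sets $B\cap\{|f_t|\leq\delta\}$ are all homeomorphic, and so contractible. They are homotopy equivalent to $X_t\cap B$, since $0$ is the only critical value.
\end{proof}

By Varchenko's theorem~\cite{Va}, the transversal singularities along a component of $\Sigma\setminus T$ are either all log canonical or all not log canonical. Let $\Sigma'$ be the closure of the union of the components where they are not, and $\Sigma''$ the closure of the union of the others. Either set may be empty.

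\begin{lema}\label{whitney}
If $n=3$ or $4$, then $X\setminus\Sigma$ is Whitney regular along $\Sigma''\setminus T$.
\end{lema}

\begin{proof}
By~\cite[II.3.9]{Te} it suffices that the transversal family be $\mu^*$-constant. Its multiplicity is constant~\cite{BP}, which settles $n=3$. A log canonical surface in $\CC^3$ has multiplicity at most $3$. For multiplicity $2$ the splitting lemma reduces the claim to plane curves. For multiplicity $3$ the tangent cone is reduced, so the generic plane section is an ordinary triple point.
\end{proof}

\section{A maximum principle for pluricanonical forms}

Given $r>0$ and a function $\calN\geq0$ on $D:=\{|t|<4r\}$, put
\[\langle\calN\rangle_\alpha:=\frac{\alpha}{\pi r^{2\alpha}}\int_{|t|<r}\calN\,|t|^{2\alpha-2}|dt|^2,\qquad [\calN]:=\frac1{r^2}\int_{r/2<|t|<3r}\calN\,|dt|^2.\]
The first expression is an average which concentrates at $t=0$ as $\alpha\to0$.

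\subsection{Projective families}

\begin{prop}\label{maxprin}
Let $p:Z\to D$ be smooth and projective of relative dimension $d\geq1$. Let $\sigma$ be a section of $K_{Z/D}^{\otimes m}$, and put $\calN(t):=\int_{Z_t}|\sigma|^{2/m}$. There is $C$, depending only on $d$, such that for $0<\alpha<\beta\leq1$
\begin{equation}\label{harnack}
\langle\calN\rangle_\beta\leq C[\calN],\qquad \langle\calN\rangle_\alpha\leq\langle\calN\rangle_\beta+C\beta[\calN].
\end{equation}
\end{prop}

\begin{proof}
\textbf{Step 1}: the construction of~\cite{VZ}. We may assume that $Z$ is connected and $\sigma\neq0$. Let $W\to Z$ be a resolution of the cyclic cover which extracts the $m$-th root of $\sigma$. After shrinking $D$ slightly, $q:W\to D$ is smooth outside a finite set $S$, and we may take $q^{-1}S$ with normal crossings. The root maps the pull-back of $K_{Z/D}^{-1}$ to $\calO_W$. It therefore induces maps
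\[R^jp_*(\Omega^{d-j}_{Z/D}\otimes K_{Z/D}^{-1})\longrightarrow E^j:=R^jq_*\Omega^{d-j}_{W/D}(\log q^{-1}S).\]
On each side the sequences $0\to dt\wedge\Omega^{i-1}_{rel}\to\Omega^i\to\Omega^i_{rel}\to0$ give a connecting operator $\theta$ raising $j$ by one. The maps above commute with $\theta$ over $D\setminus S$. On the left $\theta$ is holomorphic on all of $D$, because $p$ is smooth. Thus, if $\sigma_0\in E^0$ is the image of $1$, then $\sigma_j:=\theta^j\sigma_0$ is a holomorphic section of $E^j$ over $D$.

Over $D\setminus S$ the $E^j$ are the Hodge bundles of $R^dq_*\CC$, and $\theta$ is the Higgs field. The Hodge norm satisfies $\|\sigma_0\|^2=m\calN$. Over $D$ the $E^j$ are the graded pieces of the canonical extension~\cite{St}, so $\|\sigma_j\|$ grows at most like a power of a logarithm at $S$~\cite{Sc}. Put $a_j:=\|\sigma_j\|^2/\|\sigma_{j-1}\|^2$ and $a_0=a_{d+1}:=0$. Griffiths' curvature formula and the inequality $\|\theta^*\sigma_j\|\,\|\sigma_{j-1}\|\geq\|\sigma_j\|^2$ give, wherever $\sigma_j\neq0$,
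\begin{equation}\label{toda}
\ddb\log\|\sigma_j\|^2\geq\frac{\|\theta^*\sigma_j\|^2-\|\theta\sigma_j\|^2}{\|\sigma_j\|^2}\geq a_j-a_{j+1}.
\end{equation}

\textbf{Step 2}: consider any closed disc in $D$, rescaled to be $|t|\leq1$. Let $L$ be the maximum of the continuous function $\calN$ on $1/2\leq|t|\leq1$. We claim that
\begin{equation}\label{subh}
\calN\leq CL\ \text{ on }|t|\leq1,\qquad \calN+CL|t|^2\ \text{ is subharmonic on }|t|<1/2.
\end{equation}
Let $\gamma:=(1-|t|^2)^{-2}$, so that $\ddb\log\gamma=2\gamma$. Define $k_{d+1}:=0$ and $k_j:=k_{j+1}+2j$. For $\epsilon>0$ and $0\leq j\leq d$ put
\[\Phi_j:=\frac{\|\sigma_j\|^2e^{2k_1|t|^2}}{k_1\cdots k_j\,\gamma^j}\prod_{c\in S}|t-c|^\epsilon .\]
These functions are continuous and vanish on $S$. For $j\geq1$ they also vanish on $|t|=1$. Suppose that their maximum, over all $j$ and $t$, is attained at $(j,t_0)$ with $|t_0|<1$. At $t_0$ we then have $a_{j+1}\leq k_{j+1}\gamma$, and $a_j\geq k_j\gamma$ if $j\geq1$. By~(\ref{toda}),
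\[0\geq\ddb\log\Phi_j\geq a_j-a_{j+1}-2j\gamma+2k_1.\]
This is impossible for $j\geq1$. For $j=0$ it gives $\gamma(t_0)\geq2$, and so $|t_0|>1/2$. In all cases, then, the maximum is a value of $\Phi_0$ on the annulus. Letting $\epsilon\to0$ we get $\calN\leq CL$ and $\|\sigma_1\|^2\leq CmL\gamma$. By~(\ref{toda}) we have $m\,\ddb\calN\geq-\|\sigma_1\|^2$ outside a finite set. Finite sets are removable for continuous subharmonic functions, so~(\ref{subh}) follows.

\textbf{Step 3}: we bound $\calN$ by its mean. Take a disc with centre $t_1$ and radius $R$. Let $t_0$ maximise $(R-|t-t_1|)^2\calN(t)$ on it, and put $R':=(R-|t_0-t_1|)/2$. Then $\calN\leq4\calN(t_0)$ on $|t-t_0|\leq R'$. By~(\ref{subh}), for $c<1/2$ the value $\calN(t_0)$ is at most $4Cc^2\calN(t_0)$ plus the mean of $\calN$ on $|t-t_0|\leq cR'$. Choosing $c$ small gives
\[R^2\calN(t_1)\leq4R'^2\calN(t_0)\leq C'\int_{|t-t_1|<R}\calN|dt|^2.\]

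Now apply~(\ref{subh}) to $|t|\leq2r$. We have just shown that $L\leq C[\calN]$ there, so the first inequality of~(\ref{harnack}) holds. For the second, the circular means of a subharmonic function increase with the radius, so its averages $\langle\cdot\rangle_\alpha$ increase with $\alpha$. Moreover $\langle|t/r|^2\rangle_\beta\leq\beta$.
\end{proof}

\subsection{The local version}

\begin{prop}\label{local}
Fix $N\geq N_0$, a holomorphic function $G$ on $M$ and $a_0>0$. Put $H_\lambda:=F-\lambda h^N$. There are a ball $B$ and $r,\eta_0>0$ such that the functions
\[\calN(t):=\int_{B\cap\{H_\lambda(\cdot,t)=\eta\}}|G|^{2a}\,\Big|\frac{dz}{d_zH_\lambda}\Big|^2\]
satisfy~(\ref{harnack}) with a constant added to the right-hand sides. This constant is independent of $a\in[a_0,1/2]\cap\QQ$, of $1\leq|\lambda|\leq2$, of $0<|\eta|<\eta_0$, and of $\alpha,\beta$.
\end{prop}

\begin{proof}
By compactness we may keep $\lambda$ near a fixed $\lambda_0$. We show that $\calN$ differs by a uniformly bounded function from a function as in Proposition~\ref{maxprin}.

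Work with germs in $(z,t,\lambda)$. Let $\mm:=(z_1,\dots,z_n)$, and let $J$ be generated by the $\partial H_\lambda/\partial z_i$. By Lemma~\ref{basic}(iii), $\calO/J$ is free of some rank $\mu$ over the parameters and is supported on $z=0$. Hence $\mm^\mu\subset J$. Choose integers $k\geq\mu/a_0$ and $e>2k+n+1$. Let $Q$ be the Taylor polynomial of $H_\lambda$ in $z$ of degree $e-1$, plus a general form of degree $e$.

Since $Q-H_\lambda\in\mm J^2$, Tougeron's implicit function theorem~\cite{To} gives a change of the coordinates $z$, depending on the parameters and fixing $O$, which turns $H_\lambda$ into $Q$. The old volume form becomes $U\,dz$ for a unit $U$. By Bertini's theorem, for $(t,\lambda)=(0,\lambda_0)$ the projective closure of $V(Q)$ is smooth outside $O$. So the closures of $\{Q=\eta\}$ are smooth for $(t,\lambda)$ near $(0,\lambda_0)$ and small $\eta\neq0$.

Let $G_k,U_k$ be the Taylor polynomials of $G,U$ of degree $k-1$ in the new coordinates. The form $\omega:=dz/d_zQ$ vanishes to order $e-n-1$ at infinity. Hence, for $a=l/m$, the form $\sigma:=G_k^l(U_k\omega)^m$ is a regular pluricanonical form on these closures. The integral of $|\sigma|^{2/m}$ outside $B$ is uniformly bounded, because there the family is smooth for $\eta=0$ too.

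Inside $B$ we have $|G|^{2a}|U|^2-|G_k|^{2a}|U_k|^2=O(|z|^{2\mu})$, since $2a\leq1$. The density of $|\omega|^2$ with respect to Euclidean volume is $|d_zQ|^{-2}=O(|z|^{-2\mu})$. The fibres have bounded Euclidean volume, so the difference is bounded.
\end{proof}

\section{The log canonical model}

\subsection{Preliminaries}
We write lc for log canonical and use the terminology and basic results of~\cite{KM}. In particular, klt spaces are Cohen--Macaulay, and the reduced boundary of a plt pair is normal. We also need the following facts for analytic spaces.

\begin{enumerate}
\item[(L1)] A reduced hypersurface $H=V(\Phi)\subset M$ has a unique {\em lc model} $\pi:(\calY,\Delta)\to M$. Here $\pi$ is a projective modification and an isomorphism outside $H$, the divisor $\Delta$ is the reduced preimage of $H$, the pair is lc, and $K_\calY+\Delta$ is $\pi$-ample. This follows from the existence of canonical models for klt pairs with relatively big log canonical class~\cite[Theorem~1.8]{Fu1}, applied to a log resolution with boundary the reduced preimage of $H$ minus $\epsilon\dv\Phi$. By the negativity lemma $K_\calY+\Delta=\pi^*(K_M+H)-\calE$, where $\calE\geq0$ is exceptional and its support is the full preimage of the non-lc locus of $(M,H)$.
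\item[(L2)] A pair $(\calY,S+\Delta)$ with $S$ reduced is lc near $S$ if and only if the normalisation of $S$, with the different, is lc~\cite{Ka,Fu3}.
\item[(L3)] In an lc pair, an intersection of lc centres is a union of lc centres~\cite{Fu2}.
\item[(L4)] The reduced boundary of an lc surface pair is a nodal curve. If two reduced boundary components of an lc pair contain a subvariety of codimension $2$, then no other boundary component does, and the subvariety has coefficient $1$ in the different. If one of the two is Cartier, the pair has simple normal crossings at the general point of the subvariety. See~\cite[Theorem~4.15]{KM}.
\end{enumerate}

\subsection{The model commutes with taking fibres}

\begin{prop}\label{simult}
Suppose that $f_0$ is reduced (this is automatic if $n\geq3$). Let $(\calY,\Delta)$ be the lc model of $X$. For all small $t$ the pair $(\calY,\Delta+\calY_t)$ is lc, and $\calY_t$, with the different, is the lc model of $X_t$.
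\end{prop}

\begin{proof}
Consider first the lc model $(\calY,\Delta')$ of $X+M_0$. We claim that no exceptional divisor $V$ lies over $t=0$.

Suppose that one does. For $m$ large and divisible, $\calO(V-m\calE)$ is generated by sections. So there is a holomorphic function $G$ on $M$ with $\dv G\geq m\calE-V$ on $\calY$, with equality along $V$. Let $A(v)$ be the log discrepancy of a divisorial valuation $v$ for $(M,X+M_0-\frac1m\dv G)$. Then $A(v)\geq0$ whenever $v(t)=0$, while $A(V)=-1/m$. On a log resolution take a point of $V$ over the origin, and a monomial valuation at that point with very large weight on $V$. This gives $v$ centred at the origin with $A(v)<0$. Fix $N\geq\max(N_0,v(F))$, and $\beta\in(0,1)$ with $A(v)+\beta v(tF)<0$.

Integrate the first inequality of Proposition~\ref{local}, with $a=1/m$, against $|\eta|^{2\beta-2}|d\eta|^2|d\lambda|^2$. Both sides become integrals over subsets of $M$, and
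\[c\,(|F|+|h|^N)^{2\beta-2}\leq\int_{1\leq|\lambda|\leq2}|F-\lambda h^N|^{2\beta-2}|d\lambda|^2\leq C|F|^{2\beta-2}.\]
The right-hand side is finite, because $|G|^{2/m}|F|^{2\beta-2}$ is locally integrable where $t\neq0$. Therefore $|G|^{2/m}(|F|+|h|^N)^{2\beta-2}|t|^{2\beta-2}$ is integrable at the origin. Since $v(h^N)\geq v(F)$, this forces $A(v)+\beta v(tF)>0$. The contradiction proves the claim.

Thus $\Delta'=\Delta+\dv t$, where $\Delta$ is the reduced preimage of $X$, and $(\calY,\Delta)$ is the lc model of $X$. This gives the first assertion for $t=0$. For small $t\neq0$ it follows from Sard's theorem on a log resolution. The pair $(\calY,\Delta-\epsilon\dv F+\calY_t)$ is plt, so $\calY_t$ is normal. The second assertion now follows from (L2) and (L4).
\end{proof}

\subsection{Local models}\label{localmodels}
Suppose that $n=3$ or $4$ and that $X_0$ is not lc. Let $(\calY,\Delta)$ and $\calE$ belong to $X$. Fix $m_0$ such that $\calO(-m_0\calE)$ is invertible and generated by the ideal $I:=\pi_*\calO(-m_0\calE)$. Then
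\begin{equation}\label{support}
V(I)=\Sigma'\cup T.
\end{equation}
Outside $T$ this follows from (L2) and Bertini's theorem. By Proposition~\ref{simult}, the set $V(I)$ contains the origin and is not contained in $M_0$, so it contains $T$.

Let $Y$ be the normalisation of the strict transform of $X$, and let $E$ be the reduced zero divisor of $I\calO_Y$. By (L2) and (L4), the different of $\Delta+\calY_0$ on $Y$ is lc and equals $E+Y_0$, plus the conductor over $\Sigma''$ if $n=3$.

\begin{lema}\label{nodal}
Let $g$ generate $I\calO_Y$ at $q\in E$, and let $u$ be a holomorphic function near $q$. Translate $t$ and $u$ so that they vanish at $q$. Suppose that $(Y,E+\dv t+\dv u)$ is lc at $q$. Suppose also that its lc centres through $q$ which are not contained in $E$ are components of $V(t)$, $V(u)$ or $V(t,u)$. Then there is a finite cover $Y'\to(Y,q)$, on which $g=w^r$, of one of two types:
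\begin{enumerate}
\item $Y'$ is smooth and $(w,t,u)$ is a submersion;
\item $n=4$ and $Y'=\{xy=P(w,t,u)\}$, with $P(0)=0$ and $P(w,0,0)\not\equiv0$.
\end{enumerate}
Outside $E$, the cover is \'etale over the smooth points of $Y$, and at the points where $(w,t,u)$ is a submersion.
\end{lema}

\begin{proof}
Let $r$ be a common multiple of the coefficients of $\dv g$. Let $Y''$ be the normalisation of a component of $w^r=g$. It is \'etale over $Y\setminus E$, and $\dv w$ is reduced. Let $Y'\to Y''$ be the index one cover of the canonical class. Then $(Y',\dv w+\dv t+\dv u)$ is the crepant pull-back of the given pair. So it is lc, and its lc centres lie over those of the given pair.

Removing a Cartier divisor from an lc boundary removes all the lc centres contained in it. Hence $Y'$ is klt, and so Cohen--Macaulay. For the same reason $(Y',\dv t)$ is plt, so $V(t)$ is normal. Repeating the argument on $V(t)$ shows that $S:=V(t,u)$ is normal and that $(S,\dv w)$ is lc. If $n=3$, then $w$ is a coordinate on the smooth curve $S$. If $n=4$, the fibre of the flat map $(w,t,u)$ is smooth or a node, by (L4). In the second case the versal deformation of the node gives the equation.

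The cyclic cover $Y'\to Y''$ is \'etale in codimension one, and hence over smooth points. Its group fixes $w,t,u$. If a non-trivial element fixed a point where $(w,t,u)$ is a submersion, it would fix a divisor, which is impossible.
\end{proof}

\section{The control function}

\noindent\textbf{Setting}. Let $n=3$ or $4$. In this section $I$ is any ideal satisfying~(\ref{support}), and $Y\to X$ is any proper modification which is an isomorphism over $X\setminus\Sigma$ and makes $I\calO_Y$ invertible. We write $E$ for the zero set of $I\calO_Y$, $Y_O$ for the fibre over the origin, and $\widetilde\Sigma''$ for the closure of the preimage of $\Sigma''\setminus T$.

\begin{definition}
Let $\tau$ be $t$ or $(t,h)$. A point $q\in E$ is {\em good for $\tau$} if:
\begin{enumerate}
\item near $q$, the space $Y\setminus E$ is smooth and $\tau$ is a submersion on it;
\item there is a finite cover $(Y',q')\to(Y,q)$, \'etale over $Y\setminus E$, with a holomorphic vector field $\xi$ vanishing at $q'$, such that $\xi\tau=0$ and $\xi g=g$ for a local generator $g$ of $I\calO_Y$.
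\end{enumerate}
\end{definition}

A point of the first type in Lemma~\ref{nodal} is good, with $r\xi=w\partial_w$. A point of the second type is good if $P$ is a unit times $w^k$: absorb the unit in $x$ and take $r\xi=w\partial_w+kx\partial_x$.

Suppose that $\rho=|g|^2e^\psi$ near a good point, with $\psi$ smooth. Then $\xi\log\rho=1+\xi\psi$ is non-zero near $q'$. Hence
\begin{equation}\label{goodsub}
(\tau,\rho)\ \text{ is a submersion on }Y\setminus E\text{ near }q.
\end{equation}

\begin{prop}\label{control}
Assume that:
\begin{enumerate}
\item[(C1)] every point of $E$ over $\Sigma'\setminus T$ is good for $(t,h)$;
\item[(C2)] there is a closed countable set $K\subset Y_O$ such that the points of $Y_O\setminus K$ are good for $t$ and do not lie on $\widetilde\Sigma''$.
\end{enumerate}
Then there are $g\in I$, generating $I\calO_Y$ along $K$, and a continuous function $\rho\geq0$ on $X$ with zero set $\Sigma'\cup T$, smooth on $X\setminus\Sigma$, such that:
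\begin{enumerate}
\item $\rho=|g|^2$ near $K$ and near $\Sigma''\setminus T$;
\item $(t,h,\rho)$ is a submersion on $X\setminus\Sigma$ near $\Sigma'\setminus T$;
\item $(t,\rho)$ is a submersion on $X\setminus\Sigma$.
\end{enumerate}
If $\Sigma=T$, the same holds for families with several parameters $t$.
\end{prop}

\begin{proof}
Let $g_1,\dots,g_l$ generate $I$. Since $K$ is countable, some linear combination $g$ of them generates $I\calO_Y$ along $K$. Choose a smooth function $\kappa\geq0$ on $Y$ which vanishes near $K$ and is positive at the points of $Y_O$ where $g$ is not a generator. Put
\[\rho:=|g|^2+\kappa\sum|g_i|^2.\]
After shrinking $M$, the function $\kappa$ vanishes near $\widetilde\Sigma''$. So $\rho$ descends to $X$ and (1) holds. Property (2) follows from (C1) and~(\ref{goodsub}).

Let $\calZ_t$ be the critical set of $\rho$ on $X_t\setminus\Sigma$. We have to show that it is empty. By (C2) and~(\ref{goodsub}), we have $\rho=|g|^2$ near $\calZ_t$. So $\calZ_t$ is complex analytic and consists of critical points of $g$ at which $g\neq0$. By the curve selection lemma it does not accumulate at $O$, and we may assume $\calZ_0=\emptyset$. The union of the $\calZ_t$ does not accumulate at $\Sigma\setminus T$, by (2) and by Lemma~\ref{basic}(i),(ii). Hence $\calZ_t$ is compact, therefore finite, and it tends to $O$ as $t\to0$.

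Let $\Omega:=X_t\cap\{|h|\leq\epsilon,\ \rho\leq\delta\}$, with $|t|\ll\delta\ll\epsilon\ll1$. By (2) and Lemma~\ref{whitney}, the set $\Omega\cap\{\rho>0\}$ is Whitney stratified, and $\rho$ is a stratified submersion on it outside $\calZ_t$. This includes the strata $\Sigma''_t\setminus\{O\}$ and $|h|=\epsilon$. The zero level of $\rho$ in $\Omega$ is a point or a wedge of discs. At $x\in\calZ_t$ the local Morse data of $|g|^2$ have cohomology only in degree $n-1$, of rank $\mu(g|_{X_t},x)$. Filtering by the sublevel sets of $\rho$ we obtain
\[\operatorname{rank}H^{n-1}(\Omega)=\sum_{x\in\calZ_t}\mu(g|_{X_t},x).\]
Choose a ball $B$ and a smaller set $\Omega'$ of the same kind, with $\Omega'\subset X_t\cap B\subset\Omega$ for all small $t$. Both $\Omega$ and $\Omega'$ contain $\calZ_t$ when $t$ is small. So the same filtration shows that $H^{n-1}(\Omega)\to H^{n-1}(\Omega')$ is an isomorphism. It factors through $H^{n-1}(X_t\cap B)$, which vanishes by Lemma~\ref{basic}(iv). Hence $\calZ_t=\emptyset$.

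If $\Sigma=T$, the number of parameters plays no role in this argument or in Lemma~\ref{basic}(iv).
\end{proof}

\section{Equisingularity of the log canonical model}

We return to the setting of Subsection~\ref{localmodels} and check (C1) and (C2).

\subsection{Away from the origin}

\begin{prop}\label{cone}
Condition (C1) holds.
\end{prop}

\begin{proof}
Let $p\in\Sigma'\setminus T$, with $(t,h)(p)=(t_0,c)$. Near $p$, the function $f_{t_0}$ is a $\mu$-constant family with parameter $u:=h-c$. By Proposition~\ref{simult}, its lc model is $\calY_{t_0}$. The same proposition, applied to this family, shows that the model stays lc after adding $\dv u$. By (L2), the pair $(\calY,\Delta+\calY_{t_0}+\dv u)$ is lc over $p$, and hence so is $(Y,E+Y_{t_0}+\dv u)$. Near $p$, the map $(t,u)$ is a submersion on $X\setminus\Sigma$.

So Lemma~\ref{nodal} applies at every point over $p$. This finishes the case $n=3$. If $n=4$, each nodal model is of the first type at the neighbouring points of the fibre. Thus all points over $p$ are good outside a finite set $K$. Apply Proposition~\ref{control} to the germ of $F$ at $p$, viewed as a $\mu$-constant family of surfaces with parameters $(t,u)$. It gives a generator $g$ such that $(t,u,g)$ is a submersion on $Y\setminus E$ near $K$. The nodal covers for this $g$ are \'etale over $Y\setminus E$. Hence $P$ has no zeros with $w\neq0$, and it is a unit times a power of $w$.
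\end{proof}

\subsection{Over the origin}

\begin{prop}\label{ctwo}
Condition (C2) holds.
\end{prop}

\begin{proof}
The fibre $Y_O$ lies in $E\cap Y_0$. By (L4), outside an analytic subset of $E\cap Y_0$ of dimension at most $n-3$, the pair $(Y,E+Y_0)$ has simple normal crossings and there is no conductor. Such points are good and are not on $\widetilde\Sigma''$. This settles $n=3$.

Let $n=4$. Then $\widetilde\Sigma''\setminus E$ consists of singular points of $Y$, so good points are never on $\widetilde\Sigma''$. Let $\Gamma\subset\calY$ be the image of an irreducible curve in $Y_O$, and let $\widetilde\Gamma$ be its preimage in $Y$. It suffices to show that the points of $\widetilde\Gamma$ are good outside a closed countable set.

\textbf{Step 1}: a form which singles out $\Gamma$. The only lc centres of $(\calY,\Delta+\calY_0)$ which contain $\Gamma$ and are not contained in $\calE$ are the strict transforms of $X$, $M_0$ and $X_0$. Indeed, any other would be the strict transform of a $2$-dimensional component of $\Sigma$. Then $\Gamma$ would be a component of its intersection with $\calE$, and hence an lc centre of $(\calY,\Delta)$ by (L3). This is impossible, because $\Gamma\subset\calY_0$ and $(\calY,\Delta+\calY_0)$ is lc.

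Take a large multiple $m\geq4$ of $m_0$. Choose a section $G$ of $\calO(-m\calE)$ which vanishes on every lc centre of $(\calY,\Delta+\calY_0)$ not containing $\Gamma$, but does not vanish identically on $\Gamma$. We also regard $G$ as a function on $M$.

Take a resolution of $\calY$ on which the exceptional locus over $M$ and the divisors of $t,F,G,h$ form a simple normal crossings divisor $\sum D_i$. Let $D_0$ be the strict transform of $X$. Let $A_i$ be the log discrepancy of $D_i$ for $(M,X+M_0-\frac1m\dv G)$. It equals the log discrepancy for $(\calY,\Delta+\calY_0)$ plus $1/m$ times the order of the section $G$, so $A_i\geq0$.

Call $D_i$ {\em essential} if $A_i=0$. A component of an intersection of essential divisors maps onto an lc centre on which the section is not identically zero, so its image contains $\Gamma$. Hence {\em at most four essential divisors meet, and four meet only along curves mapping onto $\Gamma$}.

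For $\varepsilon>0$ put
\[\phi_i:=\operatorname{ord}_{D_i}F,\qquad h_i:=\operatorname{ord}_{D_i}h,\qquad \ell_i:=\operatorname{ord}_{D_i}G+\varepsilon\operatorname{ord}_{D_i}t.\]
We have $\phi_0=1$ and $h_0=\ell_0=0$. Every other essential divisor has $\ell_i>0$, by the first paragraph of this step. Every essential divisor except the strict transform of $M_0$ has $\phi_i>0$.

\textbf{Step 2}: two families of measures. Fix a smooth radial function $\chi\geq0$ of integral one, supported in $1\leq|\lambda|\leq2$. For small rational $s>0$ define measures on $X$ and on $M$ by
\begin{align*}
\nu_s&:=|G|^{2/m+2s}|t|^{2\varepsilon s-2}\Big|\frac{dz\wedge dt}{dF}\Big|^2,\\
\nu_{s,N}&:=|G|^{2/m+2s}|t|^{2\varepsilon s-2}\,\frac{\chi(F/h^N)}{|h|^{2N}}\,|dz\wedge dt|^2.
\end{align*}
We claim that, as $s\to0$:
\begin{enumerate}[(a)]
\item $s^3\nu_s$ converges weakly on $Y$ to a finite measure $\nu^\varepsilon$, supported on $\widetilde\Gamma$ and without atoms;
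\item for fixed large $N$, the mass of $\nu_{s,N}$ on a compact set not containing the origin is $O(s^{-2})$;
\item if $U$ is a small neighbourhood of the origin, then $\limsup|s^3\nu_{s,N}(U)-\nu^\varepsilon(Y)|$ tends to $0$ as $N\to\infty$.
\end{enumerate}
By (b), the upper limit in (c) does not depend on $U$.

We use a smooth partition of unity on the resolution. In a small chart with adapted coordinates $\zeta_i$ we have
\[\nu_{s,N}=\widetilde\chi(F/h^N)\,U_s\prod_i|\zeta_i|^{2A_i+2s\ell_i}\Big|\frac{d\zeta_i}{\zeta_i}\Big|^2,\qquad \widetilde\chi(\lambda):=|\lambda|^2\chi(\lambda).\]
Here $U_s$ is smooth in $(\zeta,s)$, and $A_i=1$ for a coordinate which defines no $D_i$. The measure $\nu_s$ is $U_s\prod_{i\neq0}|\zeta_i|^{2A_i+2s\ell_i}|d\zeta_i/\zeta_i|^2$ on $D_0$. A non-essential factor has bounded mass. An essential factor with $i\neq0$, multiplied by $s$, tends to $\pi/\ell_i$ times the Dirac mass at $0$. Together with Step~1, this proves (a).

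If four essential divisors pass through the centre of the chart, their intersection lies over the origin. Then one of them has $h_i>0$, and we choose the coordinates so that $h$ is a monomial.

Consider a chart which does not meet $D_0$. On the support of $\nu_{s,N}$, the sum $\sum(\phi_i-Nh_i)\log|\zeta_i|$ is bounded. With at most two essential divisors the mass is $O(s^{-2})$. With three it is again $O(s^{-2})$: one of them has $\phi_i\neq Nh_i$, so its $\log|\zeta_i|$ is confined to an interval of bounded length once the other variables are fixed. With four, the bound on the sum is independent of $N$. Taking $i$ with $h_i>0$, the interval has length $O(1/N)$, and the mass is at most $C/(Ns^3)$.

Now consider a chart centred on $D_0$. Integration in $\zeta_0$ gives a bounded function. So the mass is $O(s^{-2})$, unless there are three further essential divisors $D_1,D_2,D_3$. In that case we absorb the unit of $F$ in $\zeta_0$. Then $F/h^N=\zeta_0R$ with $R:=\prod_{i\neq0}\zeta_i^{\phi_i-Nh_i}$. For a smooth cut-off function $\kappa$,
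\[\int\widetilde\chi(\zeta_0R)\,\kappa U_s\Big|\frac{d\zeta_0}{\zeta_0}\Big|^2=(\kappa U_s)|_{\zeta_0=0}+O\big(\min(1,|R|^{-1})\big),\]
uniformly in $N$. Substitute $|\zeta_i|^2=e^{-x_i/s}$ for $i=1,2,3$. By dominated convergence, the upper limit of $s^3$ times the total error is at most a constant times
\[\int_{x_i>0,\ \sum(\phi_i-Nh_i)x_i\geq0}e^{-\sum\ell_ix_i}\,dx_1dx_2dx_3.\]
This tends to $0$ as $N\to\infty$. We have proved (b) and (c).

\textbf{Step 3}: {\em the function $\varepsilon\mapsto\varepsilon\nu^\varepsilon(Y)$ is non-decreasing}. Let $\varepsilon<\varepsilon'$, and fix a large $N$. Take the second inequality of Proposition~\ref{local}, with $a=1/m+s$, $\alpha=\varepsilon s$ and $\beta=\varepsilon's$. Average it over $\lambda$ with density $\chi$, and over $|\eta|<\delta$ uniformly. This replaces $\calN$ by $\int_B|G|^{2a}k_\delta|dz|^2$, where
\[k_\delta:=\frac1{\pi\delta^2}\int_{|F-\lambda h^N|<\delta}\chi(\lambda)|d\lambda|^2.\]
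As $\delta\to0$, the function $k_\delta$ tends to $\chi(F/h^N)|h|^{-2N}$ almost everywhere. For any $c\in(0,1)$ we have
\[k_\delta\leq C(|F|+|h|^N)^{-2}\leq C|F|^{-2}|F/h^N|^{2c}.\]
For small $c$ all the numbers $A_i+s\ell_i+c(\phi_i-Nh_i)$ are positive, so dominated convergence applies. Hence the inequality holds for
\[\calN_s(t):=\int_B|G|^{2a}\chi(F/h^N)|h|^{-2N}|dz|^2.\]
By (b) we have $[\calN_s]=O(s^{-2})$. Therefore $s^2\langle\calN_s\rangle_{\varepsilon s}\leq s^2\langle\calN_s\rangle_{\varepsilon's}+O(s)$. The left-hand side equals $\frac{\varepsilon}{\pi}r^{-2\varepsilon s}s^3\nu_{s,N}(B\times\{|t|<r\})$, and similarly for $\varepsilon'$. Let $s\to0$, then $N\to\infty$, and use (c).

\textbf{Step 4}: {\em the measure $\varepsilon\nu^\varepsilon$ is non-increasing in $\varepsilon$}. By Step~1 and Bertini's theorem, Lemma~\ref{nodal} applies at all but finitely many points of $\widetilde\Gamma$, with $u$ taken from a general pencil. Look at the neighbouring points of $\widetilde\Gamma$ in each model. We see that, outside a closed countable set, each $q\in\widetilde\Gamma$ has one of the following:
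\begin{itemize}
\item a model of the first type;
\item a nodal model in which $P(0,0,u)\equiv0$ and the Newton polygon of $P(\cdot,\cdot,u)$ is independent of $u$.
\end{itemize}
We also discard the finitely many zeros of the section $G$.

At such a point, $G\cdot(dz\wedge dt/(t\,dF))^{m}$ generates $\calO(m(K_Y+E+Y_0))$, and $G$ is a unit times $w^b$ with $b>0$. So the pull-back of $\nu_s$ to $Y'$ is
\[U_s\,|w|^{2bs}|t|^{2\varepsilon s}\Big|\omega\wedge\frac{dw}w\wedge\frac{dt}t\wedge du\Big|^2.\]
Here $\omega$ generates the relative dualising sheaf of $(w,t,u)$, and $U_s>0$ is smooth and independent of $\varepsilon$. In a model of the first type the mass is $O(s^{-2})$, so $\nu^\varepsilon=0$ near $q$.

In a nodal model $\omega=dx/x$. For a smooth function $\kappa$ with small support,
\[\int_{xy=P}\kappa\,|dx/x|^2=-\pi\,\kappa|_{x=y=0}\,\log|P|^2+O(1).\]
Let $\Lambda(x_1,x_2)$ be the minimum of $ix_1+jx_2$ over the monomials $w^it^j$ of $P$. The mean of $-\log|P|^2$ over the torus $|w|^2=e^{-x_1}$, $|t|^2=e^{-x_2}$ is $\Lambda(x_1,x_2)+O(1)$. The lower bound holds because $|P|$ is at most a constant times the largest vertex monomial. The upper bound holds because the mean is concave in $(x_1,x_2)$, and agrees with the affine function of a vertex on the open set where that monomial dominates.

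Rescale $x_1,x_2$ by $s$. It follows that near $q$ the measure $\varepsilon\nu^\varepsilon$ is a non-zero measure, independent of $\varepsilon$, multiplied by
\begin{equation}\label{mass}
\int_0^\infty\!\!\int_0^\infty\Lambda(x_1,x_2/\varepsilon)\,e^{-bx_1-x_2}\,dx_1dx_2.
\end{equation}
This is non-increasing in $\varepsilon$. By (a) the discarded points carry no mass, and Step~4 is proved.

By Steps 3 and 4, the integral~(\ref{mass}) is independent of $\varepsilon$ in each of these nodal models. So $\Lambda$ does not depend on $x_2$, which means that $P$ is a unit times a power of $w$. Hence every point which was not discarded is good.
\end{proof}

\section{Topological $R$-equivalence}

\begin{prop}\label{flow}
In the setting of Section~5, conditions (C1) and (C2) imply the conclusion of Theorem~A.
\end{prop}

\begin{proof}
Take $g$ and $\rho$ from Proposition~\ref{control}. Let $\ell$ denote $h$ near $\Sigma'\setminus T$ and $g$ near $\Sigma''\setminus T$. By Lemma~\ref{basic}(i), $(t,\ell)$ are local coordinates on $\Sigma\setminus T$. Let $\delta$ be the sum of the squared moduli of generators of the reduced ideal of $\Sigma$. By Lemma~\ref{whitney}, $(t,g,\delta)$ is a submersion on $X\setminus\Sigma$ near $\Sigma''\setminus T$.

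Fix a constant real vector field on the $t$-plane. Using a partition of unity, lift it to a smooth vector field $v$ on $X\setminus\Sigma$ such that:
\begin{itemize}
\item $v\rho=0$ everywhere;
\item $v\ell=0$ near $\Sigma\setminus T$;
\item $v\delta=0$ near $\Sigma''\setminus T$.
\end{itemize}
By Lemma~\ref{basic}(ii), it extends to a smooth lift on $M\setminus\Sigma$ with $vF=0$, and with $v\ell=0$ near $\Sigma\setminus T$. On $\Sigma\setminus T$ let $v$ be the lift with $v\ell=0$, and on $T$ the only lift. We show that the flow of $v$ exists and is continuous.

First, the trajectories in a compact set are uniformly equicontinuous. Otherwise there are arcs of trajectories, with durations tending to zero, which converge to a non-trivial continuum in some $M_{t_0}$. This continuum lies in $\Sigma$, because $v$ is locally bounded elsewhere. So it contains a point $p\in\Sigma\setminus T$. Near $p$ the function $\ell$ is constant on each arc. Hence every small sphere around $p$ meets $\Sigma\cap\{t=t_0,\ \ell=\ell(p)\}$. This is impossible, since that set is discrete.

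Second, no trajectory leaves its stratum. A trajectory in $\Sigma\setminus T$ has constant $\ell\neq0$, so it cannot reach $T$. A trajectory in $M\setminus X$ has constant $F\neq0$. A trajectory in $X\setminus\Sigma$ has constant $\rho>0$, so it could only reach $\Sigma$ at a point of $\Sigma''\setminus T$. Near such a point $\delta$ is constant and positive along it. So the trajectories which start near the origin exist for a uniform time.

Finally, a uniform limit of trajectories is a trajectory. If the limit meets $M\setminus\Sigma$, it follows the trajectory through that point, which stays in $M\setminus\Sigma$. If it lies in $\Sigma$, then $\ell$ is locally constant on it outside $T$, so it is a trajectory in $\Sigma\setminus T$ or in $T$. By the Arzel\`a--Ascoli theorem the flow is continuous.

Composing the flows for the real and imaginary directions gives the trivialisation. The reversed flows give its inverse.
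\end{proof}

\begin{proof}[Proof of Theorem A]
{\em Two variables.} By Lemma~\ref{basic}(ii), the sets $X$ and $\Sigma$ agree near $\Sigma\setminus T$. So the reduced hypersurface $X_{red}$ is smooth over $t$ outside $T$. Let $\mu_t$ be the Milnor number of its fibre at $O$. The Euler characteristic of $X_t\cap B$ is $1-\mu_0+\mu_t$, so $\mu_t$ is constant by Lemma~\ref{basic}(iv). A $\mu$-constant family of plane curves has a simultaneous embedded resolution by blowing up sections. On it, $F$ is locally a monomial in coordinates complementary to $t$. So constant vector fields lift to fields which annihilate $F$ and are tangent to all components of $V(F)$. Their flows descend to $M$.

{\em Multiplicity two.} By the splitting lemma, $F=z_n^2+F'(z_1,\dots,z_{n-1},t)$ in suitable coordinates. The family $F'$ has the same critical set and the same transversal Milnor numbers as $F$. We conclude by induction on $n$.

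{\em The case where $n=3,4$ and $X_0$ is not lc.} Apply Propositions~\ref{cone}, \ref{ctwo} and~\ref{flow}. This case includes every $f_0$ of multiplicity greater than $n$.

{\em The remaining cases.} Now $X_0$ is lc, so $\Sigma'=\emptyset$. The projectivised tangent cone of $f_0$ has finitely many singular points. For $n=4$ this is hypothesis (c). For $n=3$ the multiplicity is $3$, and log canonicity forces the tangent cone to be reduced. The multiplicity of $f_t$ is constant, by the equimultiplicity theorem for $\mu$-constant families~\cite{BP} applied to $F-h^N$ with $N$ large.

Let $I$ be the ideal of $T$, and let $Y$ be the blow-up of $X$ along $T$. Then $Y_O$ is the projectivised tangent cone of $f_0$. At its smooth points both $Y$ and $E$ are smooth over $t$, so these points are good and are not on $\widetilde\Sigma''$. Thus (C2) holds, (C1) is vacuous, and Proposition~\ref{flow} applies.
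\end{proof}

\begin{thebibliography}{99}
\bibitem{BuG} R.-O. Buchweitz, G.-M. Greuel, {\em The Milnor number and deformations of complex curve singularities}, Invent. Math. 58 (1980).
\bibitem{ET} C. Eyral, \"O. Turhan, {\em Bekka's $(c)$-regularity condition and families of line singularities with constant L\^e numbers}, arXiv:2508.14545.
\bibitem{Bo} J. Fern\'andez de Bobadilla, {\em Topological equisingularity of function germs with $1$-dimensional critical set}, arXiv:math/0603508; published version in Adv. Math. 248 (2013).
\bibitem{BP} J. Fern\'andez de Bobadilla, T. Pe\l ka, {\em Symplectic monodromy at radius zero and equimultiplicity of $\mu$-constant families}, Ann. of Math. 200 (2024).
\bibitem{Fu1} O. Fujino, {\em Minimal model program for projective morphisms between complex analytic spaces}, arXiv:2201.11315.
\bibitem{Fu2} O. Fujino, {\em Cone and contraction theorem for projective morphisms between complex analytic spaces}, arXiv:2209.06382.
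\bibitem{Fu3} O. Fujino, {\em Log canonical inversion of adjunction}, arXiv:2308.03498.
\bibitem{Ka} M. Kawakita, {\em Inversion of adjunction on log canonicity}, Invent. Math. 167 (2007).
\bibitem{Ki} H. King, {\em Topological type in families of germs}, Invent. Math. 62 (1980).
\bibitem{KM} J. Koll\'ar, S. Mori, {\em Birational geometry of algebraic varieties}, Cambridge University Press, 1998.
\bibitem{LR} L\^e D. T., C. P. Ramanujam, {\em The invariance of Milnor's number implies the invariance of the topological type}, Amer. J. Math. 98 (1976).
\bibitem{LS} L\^e D. T., K. Saito, {\em La constance du nombre de Milnor donne des bonnes stratifications}, C. R. Acad. Sci. Paris 277 (1973).
\bibitem{Ma} D. Massey, {\em L\^e cycles and hypersurface singularities}, Lecture Notes in Math. 1615, Springer, 1995.
\bibitem{Ok} T. Okuma, {\em On $(-P\cdot P)$-constant deformations of Gorenstein surface singularities}, Comment. Math. Helv. 79 (2004).
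\bibitem{OA} OpenAI, {\em Topological triviality of $\mu$-constant families of surface singularities}, preprint, September 2026, github.com/openai/math.
\bibitem{Sc} W. Schmid, {\em Variation of Hodge structure: the singularities of the period mapping}, Invent. Math. 22 (1973).
\bibitem{St} J. Steenbrink, {\em Mixed Hodge structure on the vanishing cohomology}, in Real and complex singularities (Oslo, 1976), Sijthoff and Noordhoff, 1977.
\bibitem{Te} B. Teissier, {\em Cycles \'evanescents, sections planes et conditions de Whitney}, Ast\'erisque 7--8 (1973).
\bibitem{Ti} J. G. Timourian, {\em The invariance of Milnor's number implies topological triviality}, Amer. J. Math. 99 (1977).
\bibitem{TY} W.-K. To, S.-K. Yeung, {\em Finsler metrics and Kobayashi hyperbolicity of the moduli spaces of canonically polarized manifolds}, Ann. of Math. 181 (2015).
\bibitem{To} J.-C. Tougeron, {\em Id\'eaux de fonctions diff\'erentiables}, Springer, 1972.
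\bibitem{Va} A. N. Varchenko, {\em The complex exponent of a singularity does not change along strata $\mu=\mathrm{const}$}, Funct. Anal. Appl. 16 (1982).
\bibitem{VZ} E. Viehweg, K. Zuo, {\em On the isotriviality of families of projective manifolds over curves}, J. Algebraic Geom. 10 (2001).
\end{thebibliography}

\end{document}
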